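\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\n}{\boldsymbol{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ord}{ord}

\title[Counting short closed geodesics]{Counting short closed geodesics in moduli spaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K20, 11P21; Secondary 32G15, 37E30.}
\keywords{Pseudo-Anosov maps, moduli space, lattice points, counting}

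\begin{document}

\begin{abstract}
Fix $L>0$ outside a discrete set. For $g\to\infty$, we prove an asymptotic formula for the number of closed Teichm\"uller geodesics of length at most $L/g$ in the moduli space of genus $g$. The main term is an integral power of $g$ times a singular series, and the error term saves a power of $g$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_g$ be the closed oriented surface of genus $g\geq 2$, and let $\cM_g$ be its moduli space with the Teichm\"uller metric. We count the closed geodesics of $\cM_g$ that are within a constant factor of being the shortest. By a closed geodesic we always mean a conjugacy class $[\phi]$ of pseudo-Anosov elements of the mapping class group $\Mod(S_g)$, so geodesics are oriented and need not be primitive. The length of $[\phi]$ is $\log\lambda(\phi)$, where $\lambda(\phi)$ is the dilatation.

By Arnoux and Yoccoz \cite{AY} and Ivanov \cite{Iv}, only finitely many closed geodesics of $\cM_g$ have length below a given bound. For fixed $g$ and $R\to\infty$, Eskin and Mirzakhani \cite{EM} showed that the number of those of length at most $R$ is asymptotic to $e^{hR}/hR$, with $h=6g-6$. At the other end of the spectrum, Penner \cite{Pe} proved that the least dilatation $\lambda_g$ satisfies $\log\lambda_g\asymp 1/g$. This leads, for $L>0$, to the counting function
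$$
N(g,L)=\left|\left\{[\phi]:\phi\in\Mod(S_g)\text{ pseudo-Anosov},\ \log\lambda(\phi)\leq L/g\right\}\right|.
$$
McMullen \cite{Mc} explained how to obtain such geodesics from the fibrations of a single 3-manifold. In this way Hironaka \cite{Hi}, Aaber and Dunfield \cite{AD}, and Kin and Takasawa \cite{KT} showed that $N(g,L)>0$ for large $g$ if $L>\log\frac{3+\sqrt5}{2}$. Conversely, Farb, Leininger and Margalit \cite{FLM} proved that finitely many 3-manifolds account for all the geodesics counted by $N(g,L)$, in all genera at once.

The growth of $N(g,L)$ in $g$ was studied by Leininger and Margalit \cite{LM}. They bounded it from above by a polynomial, and, for large $L$, from below by another polynomial whose degree tends to infinity with $L$. Later Agol, Leininger and Margalit (\cite{ALM}, Theorem 1.2) obtained $N(g,L)\gg g^k$ for large $g$, provided $L>3(k+1)\log 2$. These upper and lower bounds are not known to have the same degree. To our knowledge, it has remained open whether $N(g,L)$ has an exact exponent of growth, and no asymptotic formula was available, even on average over $g$.

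In this article we find the exponent and the main term. The coefficient of the main term is a finite sum
\begin{equation}\label{coeff}
c_L(g)=\sum_W w_W\,V_W(L)\,\fS_W(2g-2),
\end{equation}
where $W$ runs over certain subspaces of the first cohomology of fibered 3-manifolds. Here $w_W$ is a rational weight, $V_W(L)$ is the volume of a convex body, and $\fS_W$ is a singular series, i.e., a sum of products of $p$-adic densities. All of them are defined in Section \ref{sect2}. Throughout, $\eps$ is an arbitrarily small positive number, and in the next two statements the implicit constants depend only on $L$ and $\eps$.

\begin{theorem}\label{thm1}
There is a sequence $0<L_1\leq L_2\leq\cdots$ of real numbers tending to infinity with the following properties. If $L<L_1$, then $N(g,L)=0$ for all large $g$. If $L_d<L<L_{d+1}$, then there are $\eta>0$ and $C_L>0$ such that
$$
N(g,L)=c_L(g)\,g^{d}+O\left(g^{d-\eta}\right),
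$$
where $c_L(g)$ is the sum \eqref{coeff} over the finite set \eqref{WL}, and
$$
0\leq c_L(g)\ll g^\eps,\qquad \sum_{2\leq g\leq G}c_L(g)=C_LG+O\left(G^{1-\eta}\right).
$$
In particular,
$$
\sum_{2\leq g\leq G}N(g,L)=\frac{C_L}{d+1}\,G^{d+1}+O\left(G^{d+1-\eta}\right).
$$
\end{theorem}

The numbers $L_d$ and $C_L$ are given by \eqref{Ld} and \eqref{CL}. The theorem shows that $L_1=\liminf g\log\lambda_g$, so $L_1\leq\log\frac{3+\sqrt5}{2}$. We will also see that $L_2\leq\log(2+\sqrt3)$.

A singular series can vanish on an arithmetic progression, and there Theorem \ref{thm1} only gives an upper bound. Our second result finds the true order of $N(g,L)$ for almost all $g$ in every progression.

\begin{theorem}\label{thm2}
There is a well-ordered, hence countable, set $\cE\subset(0,\infty)$ such that the following holds for every positive $L\notin\cE$. There are $\eta>0$ and a periodic function $e(g)$, with non-negative integer values, such that $N(g,L)=0$ for all large $g$ with $e(g)=0$, while for $e(g)>0$ we have
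$$
N(g,L)=\widetilde c_L(g)\,g^{e(g)}+O\left(g^{e(g)-\eta}\right).
$$
Here $\widetilde c_L(g)\ll g^\eps$ is a finite sum of the form \eqref{coeff}, over a set depending only on $L$ and $e(g)$. The upper density of the set of $g$ with $e(g)>0$ and $\widetilde c_L(g)\notin[1/b,b]$ tends to $0$ as $b\to\infty$.
\end{theorem}

For instance, for $L\notin\cE$ the set of $g$ with $g\log\lambda_g\leq L$ differs from a periodic set by a set of density zero.

Our starting point is that of Leininger and Margalit. They used \cite{FLM} to bound $N(g,L)$ by the number of lattice points in finitely many balls, and they obtained their lower bound by counting primitive points in dilates of a cube, for one closed manifold. For an exact count two difficulties arise. The first is that the manifolds of \cite{FLM} have cusps, so the genus of a fiber is not linear in its cohomology class: it involves a sum of greatest common divisors. We have to count solutions of an equation containing these divisors, and the main step is to show that they are rarely large (Lemma \ref{lemtail}). The second is that there are infinitely many subspaces on which they are large and the genus drops, and such a subspace can dominate the count. We show that only finitely many of them matter (Lemma \ref{lemcover}).

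We do not obtain the order of growth at the values $L=L_d$, and we do not compute any $L_d$. Hironaka \cite{Hi} asked whether $g\log\lambda_g$ tends to $\log\frac{3+\sqrt5}{2}$, after McMullen \cite{Mc} had asked whether it converges. In the same spirit, one can ask whether the function $e(g)$ of Theorem \ref{thm2} is always constant.

\section{Counting fibered classes}\label{sect2}

In this section we reduce both theorems to a count of integral cohomology classes in a single rational subspace.

Let $\phi$ be a pseudo-Anosov homeomorphism of $S_g$. Remove the singular points of its invariant foliations, and let $M$ be the mapping torus of the restriction. This is an oriented cusped hyperbolic 3-manifold of finite volume. The unit ball of the Thurston norm $\|\cdot\|$ on $H^1(M;\R)$ is a compact polyhedron, and the class of the fibration lies in the open cone $\cC$ over a top-dimensional face \cite{Th}. We call $(M,\cC)$ a \emph{fibered pair}. We fix one representative of each class of fibered pairs under orientation-preserving homeomorphisms, and from now on we only consider these. An integral class is \emph{primitive} if it is not a proper multiple of an integral class.

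We need the following results of Thurston \cite{Th}, Fried (\cite{FLP}, Expos\'e 14, and \cite{Fr}), Matsumoto \cite{Ma} and McMullen (\cite{Mc}, Section 5). See also Sections 2 and 4 of \cite{LM}.

\begin{theorem}\label{fried}
Let $(M,\cC)$ be a fibered pair, obtained from $\phi$.
\begin{enumerate}[(1)]
\item Every primitive $u\in\cC$ is the class of a fibration over the circle, unique up to isotopy, whose fiber $F_u$ is connected and has Euler characteristic $-\|u\|$.
\item The fiber $F_u$ can be made transverse to the suspension flow of $\phi$. The first return map $\phi_u$ is pseudo-Anosov, and its foliations are the intersections of $F_u$ with the suspended foliations of $\phi$.
\item There is a real analytic function $f:\cC\to(0,\infty)$, homogeneous of degree $1$, with $f(u)=1/\log\lambda(\phi_u)$ for primitive $u$. It tends to $0$ at the boundary of $\cC$, and it is strictly concave on every segment not contained in a ray.
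\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{FLM}, Theorem 1.1]\label{finite}
For every $L>0$, the manifolds $M$ obtained from all $g\geq2$ and all $\phi$ with $\log\lambda(\phi)\leq L/g$ fall into finitely many homeomorphism types.
\end{theorem}

Let $\mathbb T_j$ be a torus cross-section of the $j$-th cusp of $M$. Let
$$
\rho_j:H^1(M;\Z)\to H^1(\mathbb T_j;\Z)\cong\Z^2
$$
be the restriction map, and let $n_j(u)$ be the greatest common divisor of the coordinates of $\rho_j(u)$. The suspended stable prongs meet a suitable $\mathbb T_j$ in parallel closed curves. We orient them along the flow and call $\delta_j$ the sum of their homology classes.

Let $u\in\cC$ be primitive. The fiber $F_u$ has $n_j(u)$ punctures in the $j$-th cusp. By Theorem \ref{fried}(2), the map $\phi_u$ has no interior singularities, and each of these punctures has
$$
k_j(u)=u(\delta_j)/n_j(u)
$$
prongs. (Such computations appear in \cite{Hi} and \cite{KT}.) In particular, the linear form $u\mapsto u(\delta_j)$ is positive on the open cone $\cC$. If $g(u)$ is the genus of $F_u$, the Euler--Poincar\'e formula gives
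\begin{equation}\label{euler}
\|u\|=\frac12\sum_ju(\delta_j),\qquad 2g(u)-2=\|u\|-\sum_jn_j(u).
\end{equation}

\begin{definition}
A primitive class $u\in\cC$ is \emph{good} if $k_j(u)\geq3$ for all $j$. It is \emph{$L$-short} if it is good and $g(u)\leq Lf(u)$.
\end{definition}

By \eqref{euler}, a good class satisfies
\begin{equation}\label{size}
0<\|u\|\leq 6g(u)-6.
\end{equation}
Let $\Gamma$ be the group of automorphisms of $H^1(M;\Z)$ that preserve $\cC$ and are induced by orientation-preserving homeomorphisms of $M$. It preserves a norm, so it is finite.

\begin{lemma}\label{lemorbits}
The number $N(g,L)$ is the sum, over all fibered pairs, of the number of $\Gamma$-orbits of $L$-short classes of genus $g$. Only finitely many pairs contain an $L$-short class.
\end{lemma}

\begin{proof}
Let $u$ be good. The orientation of $M$ and the class $u$ orient $F_u$. Filling in the punctures turns $\phi_u$ into a pseudo-Anosov map of $S_{g(u)}$ with the same dilatation, whose singular points are exactly the added points. By the definition of a fibered pair, every conjugacy class arises in this way.

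If two good classes give conjugate mapping classes, then the two pseudo-Anosov maps are conjugate by an orientation-preserving homeomorphism (\cite{FLP}, Expos\'e 12). This respects the singular points, so it induces an orientation-preserving homeomorphism of the two manifolds that matches the two classes, and hence the two cones. Therefore the pairs coincide and the classes lie in one $\Gamma$-orbit. Conversely, classes in one orbit have conjugate monodromies, by the uniqueness in Theorem \ref{fried}(1). The last claim follows from Theorem \ref{finite}, because a manifold has two orientations and finitely many faces.
\end{proof}

Let $W\subseteq H^1(M;\R)$ be a rational subspace that meets $\cC$, and put $d(W)=\dim W-1$. Each $\rho_j(W)$ is non-zero. We call the $j$-th cusp \emph{tied} if $\rho_j(W)$ is a line, and \emph{free} otherwise. If it is tied, then $\rho_j(u)/n_j(u)$ is the same vector for all primitive $u\in W\cap\cC$, so $k_j(u)$ has a constant value $k_j(W)$.

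\begin{definition}
The subspace $W$ is \emph{admissible} if $k_j(W)\geq3$ for every tied cusp. We regard the pair $(M,\cC)$ as part of the data of $W$.
\end{definition}

Every rational subspace containing a good class is admissible. For admissible $W$ we define a linear form on $W$ by
$$
\chi_W(u)=\frac12\sum_ju(\delta_j)-\sum_{j\text{ tied}}\frac{u(\delta_j)}{k_j(W)}.
$$
On $W\cap\cC$ we have $\|u\|/3\leq\chi_W(u)\leq\|u\|$, and for primitive $u\in W\cap\cC$
\begin{equation}\label{genus}
2g(u)-2=\chi_W(u)-\sum_{j\text{ free}}n_j(u).
\end{equation}
These classes generate the lattice of integral points of $W$, so $\chi_W$ takes integer values on it. With $d=d(W)$, we identify this lattice with $\Z\times\Z^d$ in such a way that
$$
\chi_W(u_0,u')=\kappa_Wu_0
$$
for a positive integer $\kappa_W$. We put
\begin{align*}
B_W(L)&=\{u\in W\cap\cC:\chi_W(u)=2,\ f(u)\geq1/L\},\\
\ell(W)&=\min\{1/f(u):u\in W\cap\cC,\ \chi_W(u)=2\}.
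\end{align*}
By Theorem \ref{fried}(3), the set $B_W(L)$ is compact and convex, and the minimum is attained at exactly one point. For $d\geq1$, let $V_W(L)$ be the $d$-dimensional volume of $B_W(L)$ in the coordinates $u'$. It is positive if and only if $L>\ell(W)$. We also put $w_W=|\Gamma_W|/|\Gamma|$, where $\Gamma_W\subseteq\Gamma$ is the subgroup fixing $W$ pointwise.

We now define the singular series, for $d\geq1$. Number the free cusps $1,\dots,m$. Let $\n=(n_1,\dots,n_m)$ be a tuple of positive integers, with sum $|\n|$, and let $T$ be a positive multiple of $\kappa_W$. For a prime $p$, let $\theta_p(\n,T)$ be the Haar measure of the set of $u'\in\Z_p^d$ such that $u=(T/\kappa_W,u')$ satisfies
\begin{equation}\label{local}
\ord_p u=0,\qquad \ord_p\rho_j(u)=\ord_pn_j\quad(j=1,\dots,m).
\end{equation}
The order of a vector is the least order of its coordinates. Put $\theta(\n,T)=\prod_p\theta_p(\n,T)$, and put $\theta(\n,T)=0$ if $\kappa_W\nmid T$. For a positive integer $t$ we set
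$$
\fS_W(t)=\sum_{\n}\theta(\n,t+|\n|).
$$

Here are two examples. If $m=0$, there is only the empty tuple, and $\fS_W(t)=\prod_{p\mid t/\kappa_W}(1-p^{-d})$ when $\kappa_W\mid t$. For the magic manifold and $W=H^1(M;\R)$, all three cusps are free. In the coordinates of \cite{KT}, equation \eqref{genus} becomes
$$
2g-2=x+y-z-\gcd(x,y+z)-\gcd(y,z+x)-\gcd(z,x+y).
$$
The class $(1,1,0)$ has dilatation $2+\sqrt3$, so $d(W)=2$ and $\ell(W)\leq\log(2+\sqrt3)$.

Let $N_W(g,L)$ be the number of $L$-short classes of genus $g$ in $W$.

\begin{theorem}\label{mainthm}
Let $W$ be admissible with $d=d(W)\geq1$, and let $L>0$. There is $\eta\in(0,1)$ such that the following hold, with implicit constants depending only on $W$, $L$ and $\eps$.
\begin{enumerate}[(a)]
\item We have $N_W(g,L)=V_W(L)\,\fS_W(2g-2)\,g^d+O(g^{d-\eta})$.
\item We have $\fS_W(t)\ll t^\eps$ and
$$
\sum_{2\leq g\leq G}\fS_W(2g-2)=\frac{2G}{\kappa_W\zeta(d+1)}+O\left(G^{1-\eta}\right).
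$$
\item There is a periodic set $A_W\subseteq\Z$, containing $2g(u)-2$ for every good $u\in W$, such that the upper density of the set of positive $t\in A_W$ with $\fS_W(t)<1/b$ tends to $0$ as $b\to\infty$.
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{sect3}--\ref{sect5}. We first deduce Theorems \ref{thm1} and \ref{thm2} from it. For $d\geq1$ let
\begin{equation}\label{Ld}
L_d=\inf\{\ell(W):W\text{ admissible},\ d(W)\geq d\},
\end{equation}
where all fibered pairs are allowed. The sequence is non-decreasing. The next lemma only combines known results, and its lower bound is the argument of \cite{ALM}.

\begin{lemma}\label{lemLd}
We have $\ell(W)\gg\dim W$ for every admissible $W$, and $L_d\ll d$, with absolute constants. In particular, $0<L_d<\infty$ and $L_d\to\infty$.
\end{lemma}

\begin{proof}
Kojima and McShane \cite{KM} proved that the hyperbolic volume of $M$ is at most $3\pi\|u\|/f(u)$ for primitive $u\in\cC$. By homogeneity and continuity this holds on all of $\cC$, so the volume is at most $18\pi\ell(W)$. The rank of $\pi_1(M)$, and hence $\dim W$, is at most an absolute constant times the volume \cite{Ge}.

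By Theorem 1.1 of \cite{FLM0}, for each $g\geq2$ there is a pseudo-Anosov $\phi$ acting trivially on $H_1(S_g;\Z)$ with $\log\lambda(\phi)<5$. The first cohomology of its closed mapping torus has dimension $2g+1$ and embeds in $H^1(M;\R)$. The image $W$ contains the good class of $\phi$. Its elements vanish on the meridians, so it has no free cusps. Thus $L_{2g}\leq\ell(W)\leq(g-1)\log\lambda(\phi)<5g$.
\end{proof}

\begin{lemma}\label{lemcover}
For every $L>0$ there are $L'>L$ and a finite set $\cW$ of admissible subspaces, all with $\ell(W)\leq L$, whose union contains every $L'$-short class.
\end{lemma}

\begin{proof}
We take $L'\leq L+1$, so by Lemma \ref{lemorbits} it suffices to treat one fibered pair. We prove the claim for the classes lying in a given rational subspace $W$, by induction on $\dim W$. We may assume that $W$ contains a good class, so it is admissible. If $\ell(W)\leq L$, we take $\{W\}$.

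Otherwise choose $L<L'<\ell(W)$, and let $u\in W$ be $L'$-short of genus $g$. Then $\chi_W(u)\geq2\ell(W)f(u)\geq2g\,\ell(W)/L'$, and \eqref{genus} gives
$$
\sum_{j\text{ free}}n_j(u)\geq2g\left(\frac{\ell(W)}{L'}-1\right).
$$
By \eqref{size}, there is a free cusp for which the integral vector $\rho_j(u)/n_j(u)$ is bounded in terms of $W$ and $L'$. So $\rho_j(u)$ lies on one of finitely many rational lines. As the cusp is free, the preimages of these lines are proper subspaces of $W$. We apply the inductive hypothesis to them and take the least of the resulting values of $L'$.
\end{proof}

Now let $\cW$ be any finite set of admissible subspaces with $\ell(W)\leq L$ that covers the $L$-short classes. Let $e\geq1$, and let $g$ be such that no $W\in\cW$ with $d(W)>e$ contains a good class of genus $g$. We claim that
\begin{equation}\label{general}
N(g,L)=g^e\sum_{W\in\cW,\ d(W)=e}w_WV_W(L)\fS_W(2g-2)+O\left(g^{e-\eta}\right)
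\end{equation}
for some $\eta>0$. Indeed, by Theorem \ref{mainthm}, a fixed rational subspace of dimension at most $e$ contains $O(g^{e-1+\eps})$ $L$-short classes of genus $g$; for a line this is trivial. So we may discard the members of $\cW$ with $d(W)<e$ and the pairwise intersections of those with $d(W)=e$. In each of the latter we may also discard the vectors fixed by some element of $\Gamma\setminus\Gamma_W$. A remaining class $u\in W$ has stabilizer $\Gamma_W$, so its orbit has $1/w_W$ elements. The number of orbits is the sum over all classes of the reciprocal of the orbit size. Hence \eqref{general} follows from Lemma \ref{lemorbits} and Theorem \ref{mainthm}(a).

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\cW$ from Lemma \ref{lemcover}. If $L<L_1$, it consists of lines, so there are finitely many $L$-short classes. Suppose $L_d<L<L_{d+1}$. Then $\ell(W)\leq L$ implies $d(W)\leq d$. Therefore \eqref{general} holds with $e=d$ for all $g$, and the set
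\begin{equation}\label{WL}
\cW_L=\{W\text{ admissible}:d(W)=d,\ \ell(W)<L\}
\end{equation}
is not empty.

By Theorem \ref{mainthm}, each $W\in\cW_L$ contains $\gg G^{d+1}$ $L$-short classes of genus at most $G$, for large $G$. By \eqref{size}, a proper subspace of $W$ contains $O(G^d)$ of them. Hence $W$ lies in a member of $\cW$, and by dimension it is equal to it. So $\cW_L\subseteq\cW$ is finite. The other terms of \eqref{general} have $V_W(L)=0$. This proves the formula for $N(g,L)$. The remaining claims follow from Theorem \ref{mainthm}(b) and partial summation, with
\begin{equation}\label{CL}
C_L=\frac{2}{\zeta(d+1)}\sum_{W\in\cW_L}\frac{w_WV_W(L)}{\kappa_W},
\end{equation}
which is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\cE$ be the set of $L>0$ for which the $L$-short classes cannot be covered by finitely many admissible subspaces with $\ell(W)<L$. For every $L>0$, Lemma \ref{lemcover} gives an interval $(L,L']$ disjoint from $\cE$. For small $L$ there are no $L$-short classes, by Lemmas \ref{lemLd} and \ref{lemcover}, so $\cE$ is bounded away from $0$. Thus $\cE$ contains no infinite strictly decreasing sequence.

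Let $L\notin\cE$, and let $\cW$ be a covering with all $\ell(W)<L$. Let $e(g)$ be the largest $d(W)$ among the $W\in\cW$ with $d(W)\geq1$ and $2g-2\in A_W$, and put $e(g)=0$ if there is no such $W$. This function is periodic. If $e(g)=0$, every $L$-short class of genus $g$ lies on one of the lines in $\cW$, which is impossible for large $g$. If $e(g)>0$, we apply \eqref{general} with $e=e(g)$ and call the sum $\widetilde c_L(g)$. Its upper bounds follow from Theorem \ref{mainthm}(b) and Markov's inequality. The lower bound follows from Theorem \ref{mainthm}(c), because all the $V_W(L)$ are positive.
\end{proof}

\section{A counting principle}\label{sect3}

Here we count lattice points with prescribed greatest common divisors in a convex set. We start from a form of Davenport's principle \cite{Da} whose error term does not depend on the lattice. A much more general result of this kind is Theorem 1.3 of Barroero and Widmer \cite{BW}, but for convex sets there is a short proof.

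\begin{lemma}\label{lemdav}
Let $R\geq1$, let $K\subseteq[-R,R]^d$ be convex, and let $\Lambda$ be a coset of a subgroup of index $I<\infty$ in $\Z^d$. Then
$$
|K\cap\Lambda|=\frac{\Vol(K)}{I}+O_d\left(R^{d-1}\right).
$$
\end{lemma}

\begin{proof}
The case $d=1$ is clear. In general, the first coordinates $x$ of the points of $\Lambda$ form a residue class modulo some $h\mid I$. The slices of $\Lambda$ above them are cosets of index $I/h$ in $\Z^{d-1}$. If $s(x)$ is the volume of the slice of $K$ above $x$, induction gives $|K\cap\Lambda|=(h/I)\sum_xs(x)+O(R^{d-1})$. The function $s$ is unimodal by the Brunn--Minkowski inequality, so $h\sum_xs(x)=\Vol(K)+O(hR^{d-1})$.
\end{proof}

For this section and the next we fix integers $d,\kappa\geq1$ and $m\geq0$, and linear maps $\rho_1,\dots,\rho_m:\Z^{d+1}\to\Z^2$ of rank $2$. Implicit constants may depend on these data and on $\eps$. We write $u=(u_0,u')$ and $\chi(u)=\kappa u_0$, and $|u|$ is the maximum norm. We let $\rho_0$ be the identity of $\Z^{d+1}$. For $0\leq j\leq m$, let $n_j(u)$ be the greatest common divisor of $\rho_j(u)$, taken to be $\infty$ if $\rho_j(u)=0$. We put $\n(u)=(n_1(u),\dots,n_m(u))$ and define $\theta$ and $\fS$ as in Section \ref{sect2}. For $j\geq1$, let $E_j$ be the plane of rational linear forms spanned by the two coordinates of $\rho_j$. The divisor function is $\tau$.

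Let $T$ be a positive multiple of $\kappa$. We use $u'$ as a coordinate on the hyperplane $\chi=T$, also for volumes. We write $P_T$ for the probability of an event concerning $u=(T/\kappa,u')$, where $u'$ is Haar distributed in $\widehat\Z^d=\prod_p\Z_p^d$.

\begin{lemma}\label{lemdens}
For $0\leq j\leq m$ and $k\geq1$ we have $P_T(k\mid\rho_j(u))\ll\gcd(k,T)/k^2$. Moreover, for $R\geq1$,
\begin{equation}\label{onek}
\left|\{u\in\Z^{d+1}:|u|\leq R,\ \chi(u)=T,\ n_j(u)=k\}\right|\ll R^d\,\frac{\gcd(k,T)}{k^2}.
\end{equation}
\end{lemma}

\begin{proof}
For $j=0$ the probability is at most $k^{-d}$, and it vanishes unless $k\mid T$. Let $j\geq1$. If $\chi\notin E_j$, the map $u'\mapsto\rho_j(0,u')$ has rank $2$, and the probability is $O(k^{-2})$. If $\chi\in E_j$, this map has rank $1$, and the probability is $O(k^{-1})$. In that case $a\chi$ is an integral combination of the coordinates of $\rho_j$ for a fixed integer $a\geq1$. So the probability vanishes unless $k\mid aT$, which implies $\gcd(k,T)\geq k/a$. Finally, the set in \eqref{onek} is empty unless $k\ll R$, and the condition $k\mid\rho_j(u)$ only depends on $u'$ modulo $k$.
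\end{proof}

We will sum these bounds as follows. For every positive integer $T$, every $Z\geq1$ and $0\leq\eps\leq1/2$,
\begin{equation}\label{gcdsum}
\sum_{k\geq Z}\frac{\gcd(k,T)}{k^{2-\eps}}\leq\sum_{h\mid T}h^{\eps-1}\sum_{i\geq Z/h}i^{\eps-2}\ll\tau(T)Z^{\eps-1}.
\end{equation}
In particular, $P_T$-almost surely there is a largest integer dividing $\rho_j(u)$, and we call it $n_j(u)$ again. With this notation $\theta(\n,T)=P_T(n_0(u)=1,\ \n(u)=\n)$.

\begin{theorem}\label{counttheorem}
Let $T$ be a positive integer, let $R\geq1$, and let $K$ be a convex subset of $\{u\in\R^{d+1}:\chi(u)=T,\ |u|\leq R\}$. The number of primitive $u\in K$ with $\n(u)=\n$ is
$$
\theta(\n,T)\Vol(K)+O\left(R^{d-\frac1{m+3}}\right),
$$
uniformly in $\n$, $T$ and $K$.
\end{theorem}

\begin{proof}
We may assume $\kappa\mid T$ and $T\leq\kappa R$. Put $n_0=1$, and let $\Phi(u)$ be the indicator function of the condition that $n_j(u)=n_j$ for $0\leq j\leq m$. For $Z\geq1$ let
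$$
\Phi_Z(u)=\prod_{j=0}^m\ \sum_{l\leq Z,\ ln_j\mid\rho_j(u)}\mu(l).
$$
Expanding the product, we get at most $Z^{m+1}$ systems of linear congruences in $u'$. Each defines the empty set or a coset of finite index. By Lemma \ref{lemdav}, the sum of $\Phi_Z$ over the integral points of $K$ is
$$
\Vol(K)\int\Phi_Z\,dP_T+O\left(Z^{m+1}R^{d-1}\right).
$$

Let $k=\max_{0\leq j\leq m}n_j(u)$. If $k\leq Z$, then $\Phi_Z(u)=\Phi(u)$ by M\"obius inversion. If $Z<k<\infty$, then $|\Phi_Z(u)-\Phi(u)|\leq1+\prod_j\tau(n_j(u))\ll k^\eps$. There are $O(R^{d-1})$ integral points of $K$ with $k=\infty$, and at these $|\Phi_Z|\leq Z^{m+1}$. By Lemma \ref{lemdens} and \eqref{gcdsum}, we may therefore replace $\Phi_Z$ by $\Phi$ in both the sum and the integral, at a total cost of
$$
O\left(R^d\tau(T)Z^{\eps-1}+Z^{m+1}R^{d-1}\right).
$$
The claim follows on taking $Z=R^{1/(m+2)}$ and $\eps$ small.
\end{proof}

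\section{A singular series}\label{sect4}

In this section we study the equation
\begin{equation}\label{eqn}
\chi(u)-\sum_{j=1}^mn_j(u)=t
\end{equation}
and its singular series $\fS(t)$. We first show that few solutions have a large $n_j(u)$. This does not follow directly from \eqref{onek}, because the hyperplane containing $u$ moves with $\n(u)$.

If $E_i=E_j$, then $\rho_j$ is $\rho_i$ followed by an element of $\mathrm{GL}_2(\Q)$. So there is a fixed integer $a_0\geq1$ such that
\begin{equation}\label{ratio}
n_i(u)\mid a_0n_j(u)\quad\text{whenever }E_i=E_j,
\end{equation}
and likewise over each $\Z_p$. In particular, $n_j(u)/n_i(u)$ then takes finitely many values.

\begin{lemma}\label{lemtail}
Let $m\geq1$. There is a finite union $X$ of rational hyperplanes through the origin with the following property. For $1\leq t\leq R$ and $Y\geq1$, the number of integral solutions $u\notin X$ of \eqref{eqn} with $|u|\leq R$ and $\max_{j\geq1}n_j(u)\geq Y$ is $O(R^{d+\eps}Y^{-1/2})$.
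\end{lemma}

\begin{proof}
By symmetry and dyadic summation, we may assume that the maximum is $n_1(u)$ and that $Y\leq n_1(u)<2Y$. Then $Y\ll R$. Let $r$ be the sum of the $n_j(u)$ with $E_j\neq E_1$. By \eqref{ratio}, equation \eqref{eqn} reads
$$
\chi(u)=t+r+\frac ab\,n_1(u),
$$
where $a/b$ belongs to a fixed finite set of positive rationals.

Suppose first that $r\leq Y^{1/2}$. Fix $r$, $a/b$ and $k=n_1(u)$. Then $T=\chi(u)$ is fixed, and $\gcd(k,T)$ divides $bT-ak=b(t+r)$. By \eqref{onek} and \eqref{gcdsum}, the number of these solutions is
$$
\ll\sum_{a/b}\ \sum_{0\leq r\leq Y^{1/2}}\ \sum_{k\geq Y}R^d\,\frac{\gcd(k,b(t+r))}{k^2}\ll R^{d+\eps}Y^{-1/2}.
$$

Now suppose that $r>Y^{1/2}$. We may assume that $E_2\neq E_1$ and $n_2(u)\gg Y^{1/2}$. From the equation we only keep the information $\chi(u)=t+O(Y)$. Choose a basis $y_1,y_2,x_1,\dots,x_{d-1}$ of the rational linear forms such that, for $i=1,2$, the plane $E_i$ is spanned by $y_i$ and one of the $x$'s. This is the same $x$ for both planes if $E_1\cap E_2\neq0$. After scaling, all these forms are integral, and the two spanning $E_i$ are integral combinations of the coordinates of $\rho_i$. We include the kernels of the $x$'s in $X$.

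Write $n_i=n_i(u)$. Each of $n_1,n_2$ divides a non-zero coordinate of $x=(x_1(u),\dots,x_{d-1}(u))$, so for given $x$ there are $O(R^\eps)$ possible pairs $(n_1,n_2)$. Moreover, $y_i(u)$ is a multiple of $n_i$, and $n_2<2Y$. We expand $\chi$ in our basis and distinguish three cases.
\begin{itemize}
\item If $y_1$ occurs in $\chi$, there are $O(R^{d-1})$ choices for $x$, then $O(R/n_2)$ for $y_2$, and then $O(1)$ for $y_1$.
\item If $y_2$ occurs in $\chi$, there are $O(R^{d-1})$ choices for $x$, then $O(R/Y)$ for $y_1$, and then $O(Y/n_2)$ for $y_2$.
\item If neither occurs, there are $O(YR^{d-2})$ choices for $x$, then $O(R/Y)$ for $y_1$, and $O(R/n_2)$ for $y_2$.
\end{itemize}
Since $n_2\gg Y^{1/2}$, each case gives $O(R^{d+\eps}Y^{-1/2})$ solutions.
\end{proof}

\begin{lemma}\label{lemseries}
For $t\geq1$ and $Y\geq1$ we have
\begin{equation}\label{seriestail}
\sum_{\n:\ n_j\geq Y\text{ for some }j}\theta(\n,t+|\n|)\ll t^\eps Y^{-1/3}.
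\end{equation}
Moreover, $\fS(t)\ll t^\eps$, and for some $\eta>0$
$$
\sum_{1\leq t\leq x}\fS(t)=\frac{x}{\kappa\,\zeta(d+1)}+O\left(x^{1-\eta}\right).
$$
\end{lemma}

\begin{proof}
For \eqref{seriestail} we may assume $m\geq1$, and it suffices to bound the part $\Sigma$ of the sum with $Y\leq\max n_j<2Y$. Put $R=(t+2mY)^{(m+1)(m+3)}$. For each of the $O(Y^m)$ tuples, we apply Theorem \ref{counttheorem} to the cube $|u'|\leq R$ in the hyperplane $\chi=t+|\n|$. There are $O(Y)$ such cubes, and each contains $O(R^{d-1})$ integral points of $X$. By Lemma \ref{lemtail},
$$
R^d\,\Sigma\ll R^{d+\eps}Y^{-1/2}+YR^{d-1}+Y^mR^{d-\frac1{m+3}}\ll R^{d+\eps}Y^{-1/2}.
$$
As $\eps$ is arbitrary, this gives \eqref{seriestail}. Taking $Y=1$ we get $\fS(t)\ll t^\eps$, which is trivial for $m=0$.

For the mean value put $Y=x^{1/(m+2)}$. Restricting to the tuples with all $n_j<Y$ costs $O(x^{1+\eps}Y^{-1/3})$. Next, replacing $\theta(\n,t+|\n|)$ by $\theta(\n,t)$ in the sum over $t\leq x$ costs $O(Y^{m+1})$. Restoring all tuples then costs $O(x^{1+\eps}/Y)$, by Lemma \ref{lemdens} and \eqref{gcdsum}. We are left with
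$$
\sum_{t\leq x,\ \kappa\mid t}P_t(n_0(u)=1)=\sum_{1\leq u_0\leq x/\kappa}\ \sum_{l\mid u_0}\frac{\mu(l)}{l^d}=\frac{x}{\kappa\,\zeta(d+1)}+O(\log 2x),
$$
as required.
\end{proof}

It remains to find where $\fS$ is not small. Let $A_{\n}$ be the set of $t\in\Z$ such that, for every prime $p$, some $u\in\Z_p^{d+1}$ satisfies \eqref{local} and $\chi(u)=t+|\n|$. If \eqref{eqn} has a primitive solution $u$, then $t\in A_{\n(u)}$.

Fix a finite set $\cP$ of primes that contains the divisors of $\kappa a_0$ and the primes up to $2m+2$. We take it so large that, for $p\notin\cP$, reduction modulo $p$ preserves the rank of every set of forms chosen among $\chi$ and the coordinates of $\rho_1,\dots,\rho_m$. Let $T$ be a multiple of $\kappa$, and let $p\notin\cP$ divide no $n_j$. The case distinction in the proof of Lemma \ref{lemdens} gives
$$
\theta_p(\n,T)\geq1-\frac m{p^2}\quad\text{if }p\nmid T,\qquad\theta_p(\n,T)\geq1-\frac{m+1}p\quad\text{if }p\mid T.
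$$
At each of the finitely many other primes, \eqref{local} is a congruence condition on $u$. Therefore $A_{\n}$ is periodic and, with Euler's function $\varphi$,
\begin{equation}\label{lower}
\theta(\n,T)\gg_{\n}\left(\frac{\varphi(T)}T\right)^{m+1}\quad\text{for }T=t+|\n|,\ t\in A_{\n},\ t\geq1.
\end{equation}

\begin{lemma}\label{lemsupport}
There is a periodic set $A\subseteq\Z$, containing every $A_{\n}$, such that the upper density of the set of positive $t\in A$ with $\fS(t)<1/b$ tends to $0$ as $b\to\infty$.
\end{lemma}

\begin{proof}
The function $T/\varphi(T)$ has bounded mean value. So, by \eqref{lower}, the density statement holds for each $A_{\n}$ in place of $A$. It is then enough to find a periodic $A\supseteq\bigcup A_{\n}$ that is covered by finitely many $A_{\n}$ up to a set of arbitrarily small density.

If $m=0$, there is only one tuple. If $d=1$ and $A_{\n}\neq\emptyset$, then $n_j$ divides $\det\rho_j$ for each $j$. In both cases we take $A=\bigcup A_{\n}$. Now let $m\geq1$ and $d\geq2$. Renumber so that $E_1,\dots,E_h$ are the distinct planes, and put $J_i=\{j:E_j=E_i\}$ for $i\leq h$. If $A_{\n}\neq\emptyset$, then by \eqref{ratio} the ratios $r_j=n_j/n_i$, for $j\in J_i$, lie in a finite set and are units outside $\cP$. It suffices to treat the tuples with one fixed system of ratios. With $c_i=\sum_{j\in J_i}r_j$ we have $|\n|=\sum_{i\leq h}c_in_i$.

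We first construct $A$. For $p\in\cP$ consider the pairs $(u,z)\in\Z_p^{d+1}\times(\Z_p\setminus\{0\})^h$ with
$$
\ord_pu=0,\qquad\ord_p\rho_j(u)=\ord_p(r_jz_i)\quad(i\leq h,\ j\in J_i).
$$
Let $D_p\subseteq\Z_p$ be the set of values of $\psi(u,z)=\chi(u)-\sum c_iz_i$ on these pairs. It is open and stable under multiplication by $\Z_p^\times$. So its closure $\overline D_p$ is contained in $D_p\cup\{0\}$.

We claim that $\overline D_p$ is open. Suppose that $\psi(u,z)$ tends to $0$ through non-zero values along a sequence of pairs. We must show that $\overline D_p$ contains a neighborhood of $0$. If some $\ord_pz_i$ is bounded along a subsequence, we multiply $z_i$ by elements of $1+p\Z_p$. This shows that $D_p$ contains balls of a fixed radius around these values, and we are done. Otherwise all $\rho_j(u)$, $j\geq1$, tend to $0$. Write $u=v+w$, with $v$ in the common kernel $U$ of $\rho_1,\dots,\rho_m$ and $w$ in a fixed complement of $U$ in $\Z_p^{d+1}$. Eventually $p\mid w$, and hence $\ord_pv=0$. If $\chi$ is non-zero on $U$, we add elements of $pU$ to $u$ and again obtain balls of a fixed radius. If $\chi$ vanishes on $U$, the pairs $(v+p^kw,p^kz)$ give the values $p^k\psi(u,z)$ for all $k\geq0$. Then $D_p$ contains all sufficiently small non-zero elements. This proves the claim.

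Hence the set
$$
A=\{t\in\Z:t\in\overline D_p\text{ for all }p\in\cP\}
$$
is periodic. It contains our sets $A_{\n}$, and its density is the measure of $D=\prod_{p\in\cP}D_p$.

Take a point of $D$, given by one pair $(u,z)$ for each $p\in\cP$. Let $s_i$ be the positive integer composed of primes of $\cP$ that has the same order as $z_i$ at each of them. For distinct primes $q_1,\dots,q_h\notin\cP$ we consider the tuple of positive integers
\begin{equation}\label{tuple}
n_j=r_js_iq_i\qquad(i\leq h,\ j\in J_i).
\end{equation}
If $t$ is close to the given point and $q_i$ is close to $z_i/s_i$ at each $p\in\cP$, then $t+|\n|$ is close to $\chi(u)$. A small change of $u_0$ makes them equal and preserves \eqref{local}. So there are a power $Q$ of $\prod_{p\in\cP}p$, a class $a$ modulo $Q$ containing the given point, and invertible classes $a_i$ modulo $Q$, such that the conditions for $t\in A_{\n}$ hold at all $p\in\cP$ whenever $t\equiv a$ and $q_i\equiv a_i$. Finitely many such classes $a$ cover any compact subset of $D$, so they cover $A$ up to arbitrarily small density. It is therefore enough to treat one of them.

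The conditions for $t\in A_{\n}$ always hold at the primes outside $\cP\cup\{q_1,\dots,q_h\}$. Put $T=t+|\n|$. We claim that they hold at $q=q_i$ provided that
\begin{equation}\label{cond}
q\mid T\ \text{ if }\chi\in E_i,\qquad q\nmid T\ \text{ if }\chi\notin E_i.
\end{equation}
The kernel of $\rho_i$ modulo $q$ has dimension $d-1\geq1$. No $\rho_j$ with $j\notin J_i$ vanishes identically on it, and neither does $\chi$ if $\chi\notin E_i$. As $q>m+1$, it contains a non-zero vector at which none of these vanishes. After scaling, this vector satisfies $\chi\equiv T$ modulo $q$. If $\chi\notin E_i$, we lift it to $u\in\Z_q^{d+1}$ with $\chi(u)=T$ and $\rho_i(u)=(q,0)$. If $\chi\in E_i$, we complete $\chi$ to a basis $\chi,x$ of the $\Z_q$-span of the coordinates of $\rho_i$, and we lift it so that $\chi(u)=T$ and $x(u)=q$. In both cases \eqref{local} holds, as claimed.

For a fixed tuple of primes, \eqref{cond} is a condition on $t$ modulo $q_i$. Its density $\omega_i(q_i)$ is $1/q_i$ or $1-1/q_i$. By Dirichlet's theorem, we can choose disjoint finite sets $\mathcal Q_i$ of primes $q\equiv a_i$ modulo $Q$ for which all the sums $\sigma_i=\sum_{q\in\mathcal Q_i}\omega_i(q)$ are as large as we wish. Let $\nu(t)$ be the number of $(q_1,\dots,q_h)\in\prod\mathcal Q_i$ such that \eqref{cond} holds for every $i$. By the Chinese remainder theorem, on the class $a$ modulo $Q$ the function $\nu$ has mean $\prod\sigma_i$ and mean square at most $\prod(\sigma_i^2+\sigma_i)$. By the Cauchy--Schwarz inequality, it is positive on a proportion at least $\prod(1+1/\sigma_i)^{-1}$ of the class. Every such $t$ lies in $A_{\n}$ for one of finitely many tuples \eqref{tuple}, and this completes the proof.
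\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sect5}

We fix an admissible $W$ with $d=d(W)\geq1$. We apply the last two sections to $\chi=\chi_W$ and to the restriction maps $\rho_1,\dots,\rho_m$ of the free cusps. By \eqref{genus} and \eqref{size}, a good class of genus $g$ in $W$ is a solution of \eqref{eqn} with $t=2g-2$ and $|u|\ll g$.

\begin{lemma}\label{lemgood}
There are $O(g^{d+\eps})$ good classes of genus $g$ in $W$. For $Y\geq1$, only $O(g^{d+\eps}Y^{-1/2})$ of them have $n_j(u)\geq Y$ for some free cusp.
\end{lemma}

\begin{proof}
We use induction on $d$, starting from the fact that a line contains at most one good class. If $m=0$, the classes lie in the hyperplane $\chi=2g-2$, and there is nothing more to prove. Let $m\geq1$. We may assume $Y\ll g$. Lemma \ref{lemtail} gives the second bound for the classes outside $X$. A hyperplane of $X$ either contains no good class or is admissible, so by induction it contains $O(g^{d-1+\eps})$ good classes of genus $g$. This proves the second bound, and the first is its case $Y=1$.
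\end{proof}

\begin{lemma}\label{lemvol}
For every $L>0$ there is $\alpha\in(0,1]$ such that $V_W(L')=V_W(L)+O(|L'-L|^\alpha)$ for $L'$ near $L$.
\end{lemma}

\begin{proof}
If $L<\ell(W)$, then $V_W$ vanishes near $L$. Since $f$ is concave, the Brunn--Minkowski inequality shows that $x\mapsto V_W(1/x)^{1/d}$ is concave on $(0,1/\ell(W))$. It is thus locally Lipschitz, which settles the case $L>\ell(W)$. Finally let $L=\ell(W)$, so that $B_W(L)$ is a single point $u_*$. The analytic function $1/L-f$ is non-negative on the compact set $B_W(2L)$ and vanishes only at $u_*$. By the {\L}ojasiewicz inequality (\cite{BM}, Theorem 6.4), it is $\gg|u-u_*|^{1/\alpha}$ there, for some $\alpha\in(0,1]$. Hence $B_W(L')$ is empty or has diameter $O(|L'-L|^\alpha)$.
\end{proof}

We now prove (a). Let $g$ be large and put
$$
Y=g^{\frac1{(m+1)(m+3)}}.
$$
Fix $\n$ with all $n_j<Y$, and let $T=2g-2+|\n|=2g+O(Y)$. Consider the convex set
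$$
K=\{u\in W\cap\cC:\chi(u)=T,\ f(u)\geq g/L\}=\frac T2\,B_W\left(\frac{LT}{2g}\right).
$$
Every $L$-short class of genus $g$ with $\n(u)=\n$ lies in $K$. Conversely, let $u\in K$ be primitive with $\n(u)=\n$. It has genus $g$ by \eqref{genus}. Since $2u/T$ lies in the compact subset $B_W(2L)$ of $\cC$, we have $|u|\ll g$ and $u(\delta_j)\gg g$. So $k_j(u)\gg g/Y$ for every free cusp, while $k_j(u)\geq3$ for the tied cusps because $W$ is admissible. Thus $u$ is good, and it is $L$-short.

By Lemma \ref{lemvol}, $\Vol(K)=V_W(L)g^d+O(g^d(Y/g)^\alpha)$. We apply Theorem \ref{counttheorem} to $K$ and sum over the at most $Y^m$ tuples. The remaining classes are bounded by Lemma \ref{lemgood}, and the singular series is completed by Lemma \ref{lemseries}. We obtain
\begin{multline*}
N_W(g,L)=V_W(L)\,\fS_W(2g-2)\,g^d\\
+O\left(g^{d+\eps}(Y/g)^\alpha+Y^mg^{d-\frac1{m+3}}+g^{d+\eps}Y^{-1/3}\right).
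\end{multline*}
The middle error term equals $g^d/Y$, so (a) follows on taking $\eps$ small.

Part (b) follows from Lemma \ref{lemseries} with $x=2G-2$, once we know that $\fS_W(t)=0$ for odd $t$. Suppose that some $A_{\n}$ contains an odd number. Being periodic, it contains arbitrarily large odd $t$, and for these $\theta(\n,t+|\n|)\gg t^{-\eps}$ by \eqref{lower}. Fix a $d$-dimensional ball $K_0$ in $\{u\in W\cap\cC:\chi(u)=1\}$. For large $t$, Theorem \ref{counttheorem} applied to $(t+|\n|)K_0$ gives a primitive $u\in W\cap\cC$ solving \eqref{eqn}. By \eqref{genus} we get $t=2g(u)-2$, which is a contradiction.

Finally, (c) is Lemma \ref{lemsupport} with $A_W=A$, because $2g(u)-2\in A_{\n(u)}$ for every good $u\in W$. This completes the proof of Theorem \ref{mainthm}.

\begin{thebibliography}{99}

\bibitem{AD} J. W. Aaber and N. Dunfield, \emph{Closed surface bundles of least volume}, Algebr. Geom. Topol. \textbf{10} (2010), 2315--2342.

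\bibitem{ALM} I. Agol, C. J. Leininger, and D. Margalit, \emph{Pseudo-Anosov stretch factors and homology of mapping tori}, J. Lond. Math. Soc. (2) \textbf{93} (2016), 664--682, arXiv:1409.6983.

\bibitem{AY} P. Arnoux and J.-C. Yoccoz, \emph{Construction de diff\'eomorphismes pseudo-Anosov}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{292} (1981), 75--78.

\bibitem{BW} F. Barroero and M. Widmer, \emph{Counting lattice points and o-minimal structures}, Int. Math. Res. Not. IMRN (2014), no.~18, 4932--4957.

\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{67} (1988), 5--42.

\bibitem{Da} H. Davenport, \emph{On a principle of Lipschitz}, J. London Math. Soc. \textbf{26} (1951), 179--183.

\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. \textbf{5} (2011), 71--105.

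\bibitem{FLM0} B. Farb, C. J. Leininger, and D. Margalit, \emph{The lower central series and pseudo-Anosov dilatations}, Amer. J. Math. \textbf{130} (2008), 799--827.

\bibitem{FLM} B. Farb, C. J. Leininger, and D. Margalit, \emph{Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds}, Adv. Math. \textbf{228} (2011), 1466--1502.

\bibitem{FLP} A. Fathi, F. Laudenbach, and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67}, Soc. Math. France, 1979.

\bibitem{Fr} D. Fried, \emph{Flow equivalence, hyperbolic systems and a new zeta function for flows}, Comment. Math. Helv. \textbf{57} (1982), 237--259.

\bibitem{Ge} T. Gelander, \emph{Volume versus rank of lattices}, J. Reine Angew. Math. \textbf{661} (2011), 237--248.

\bibitem{Hi} E. Hironaka, \emph{Small dilatation mapping classes coming from the simplest hyperbolic braid}, Algebr. Geom. Topol. \textbf{10} (2010), 2041--2060.

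\bibitem{Iv} N. V. Ivanov, \emph{Coefficients of expansion of pseudo-Anosov homeomorphisms}, Zap. Nauchn. Sem. LOMI \textbf{167} (1988), 111--116.

\bibitem{KT} E. Kin and M. Takasawa, \emph{Pseudo-Anosovs on closed surfaces having small entropy and the Whitehead sister link exterior}, J. Math. Soc. Japan \textbf{65} (2013), 411--446.

\bibitem{KM} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018), 2403--2426.

\bibitem{LM} C. J. Leininger and D. Margalit, \emph{On the number and location of short geodesics in moduli space}, J. Topol. \textbf{6} (2013), 30--48, arXiv:1110.6434.

\bibitem{Ma} S. Matsumoto, \emph{Topological entropy and Thurston's norm of atoroidal surface bundles over the circle}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{34} (1987), 763--778.

\bibitem{Mc} C. T. McMullen, \emph{Polynomial invariants for fibered 3-manifolds and Teichm\"uller geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 519--560.

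\bibitem{Pe} R. C. Penner, \emph{Bounds on least dilatations}, Proc. Amer. Math. Soc. \textbf{113} (1991), 443--450.

\bibitem{Th} W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no.~339, 99--130.

\end{thebibliography}

\end{document}
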